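\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem*{notation}{Notation}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{Erd\H{o}s-Ko-Rado for random hypergraphs: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sharp threshold for the property that every largest intersecting subfamily of the random $k$-uniform hypergraph $\cH^k(n,p)$ is a star. It was previously known only for $k$ up to about $\frac12\sqrt{n\ln n}$. For $n=2k+1$ the threshold is $3/4$. More precisely, we prove for all $n>2k$ the conjecture of Hamm and Kahn that generic families and Hilton-Milner families are the only obstructions to this property.

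We also sharpen a theorem of Gauy, H\`an and Oliveira. Let $N=\binom nk$ and $D=\binom{n-k}k$. If $k\ge\sqrt{10n\ln\ln n}$ and $pD\to\infty$, then with high probability the largest intersecting subfamily has size $(1+o(1))\max\{p\frac knN,\,2\frac ND\ln(pD)\}$.
\end{abstract}

\section{Introduction}

A family of sets is \emph{intersecting} if no two of its members are disjoint. For $x\in[n]=\{1,\dots,n\}$, the \emph{star} $\cF_x$ consists of all $k$-subsets of $[n]$ that contain $x$. By the Erd\H{o}s-Ko-Rado theorem \cite{EKR}, for $n>2k$ the stars are the largest intersecting subfamilies of $\binom{[n]}k$.

Balogh, Bohman and Mubayi \cite{BBM} asked what remains of this theorem in the random hypergraph $\cH=\cH^k(n,p)$, which contains each $k$-set independently with probability $p$. One question is to find $i(\cH)$, the maximum size of an intersecting subfamily of $\cH$. A finer one is to decide whether $\cH$ \emph{is EKR}, meaning that every intersecting subfamily of that size is contained in a star.

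\begin{notation}
Throughout, $k=k(n)<n/2$, $p=p(n)$, and
\[
N=\binom nk,\qquad D=\binom{n-k}k,\qquad M=\binom{n-1}{k-1},\qquad d=\binom{n-k-1}{k-1}.
\]
We write $\deg(x)=|\cH\cap\cF_x|$ and $\Delta=\max_x\deg(x)$. Limits refer to $n\to\infty$, and ``a.a.s.'' means with probability tending to one. We assume that $n$ is large and ignore rounding where it does not matter.
\end{notation}

On the first question, Gauy, H\`an and Oliveira proved the following.

\begin{proposition}[\cite{GHO}]\label{prop:GHO}
For each $0<\eps<1$ there is $C>0$ such that, for $k\ge2$, a.a.s.
\begin{enumerate}
\item[(1)] $i(\cH)=(1\pm\eps)pM$ if $pD\ge C(n/k)\ln^2(n/k)$;
\item[(2)] $(1-\eps)\frac ND\ln(pD)\le i(\cH)\le C\frac ND\ln(pD)$ if $1\ll pD\le(n/k)^{1-\eps}$ and $k\gg\sqrt{n\ln n}$.
\end{enumerate}
\end{proposition}

Our first result finds the constant in (2) and covers the interval between the two ranges.

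\begin{theorem}\label{thm:size}
If $k\ge\sqrt{10n\ln\ln n}$ and $pD\to\infty$, then a.a.s.
\[
i(\cH)=(1+o(1))\max\Big\{pM,\ 2\frac ND\ln(pD)\Big\}.
\]
\end{theorem}

Thus, if moreover $k=o(n)$, stars become asymptotically optimal at $pD=(2+o(1))(n/k)\ln(n/k)$.

For the second question, Hamm and Kahn \cite{HK1} identified two obstructions. If pairs of sets intersected independently, the expected number of intersecting subfamilies of size $t$ would be about
\[
\Lambda(t)=\binom{pN}t\Big(1-\frac DN\Big)^{\binom t2},
\]
and such ``generic'' families may be larger than every star. The other obstruction is a \emph{Hilton-Milner family}: an intersecting family with no common element, in which some element lies in all members but one. The following conditions exclude them.
\begin{enumerate}
\item[(G)] For some $\eps_n\to0$, a.a.s.\ either $\Delta\le2$ or $\Lambda(\Delta)\le\eps_n$.
\item[(HM)] A.a.s.\ $\cH$ contains no Hilton-Milner family with at least $\Delta$ members.
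\end{enumerate}

\begin{proposition}[\cite{HK1}]\label{prop:HK}
Fix $c<1/4$ and let $k<\sqrt{cn\ln n}$. Then $\cH$ is a.a.s.\ EKR if and only if \emph{(G)} holds.
\end{proposition}

Much less was known for larger $k$. Balogh, Das, Delcourt, Liu and Sharifzadeh \cite{BDDLS} treated $k\le n/4$, with a bound on $p$ that exceeds the threshold by a factor exponential in $k$. For $n=2k+1$, Hamm and Kahn \cite{HK2} showed that $p>1-\eps$ suffices for a small constant $\eps$. They conjectured in \cite{HK1} that (G) and (HM) together suffice for every $k$. We prove this.

\begin{theorem}\label{thm:conj}
For all $k<n/2$ and all $p$, if \emph{(G)} and \emph{(HM)} hold, then $\cH$ is a.a.s.\ EKR.
\end{theorem}

We also locate the threshold in the whole range left open by Proposition~\ref{prop:HK}.

\begin{theorem}\label{thm:threshold}
Fix $c,\eps>0$ and let $k\ge c\sqrt{n\ln n}$. Put $p_0=3/4$ if $n=2k+1$, and
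\[
p_0=\frac1d\max\Big\{2\ln\frac nk,\ \ln\frac Nd\Big\}\qquad\text{if }n\ge2k+2.
\]
If $p\ge(1+\eps)p_0$, then a.a.s.\ $\cH$ is EKR. If $D^{-1}\ll p\le(1-\eps)p_0$, then a.a.s.\ it is not.
\end{theorem}

The two terms in the maximum come from the two obstructions. They cross at $k\sim\sqrt{\frac12n\ln n}$.

\paragraph{Related results and organization.}
We work in the Kneser graph on $V=\binom{[n]}k$, in which disjoint sets are adjacent. The analogous threshold when its \emph{edges} are deleted at random was settled by Balogh, Krueger and Luo \cite{BKL}, and Li \cite{Li} recently counted its independent sets for $n\le2k+2$. Balogh and Krueger \cite{BK} obtained the threshold $3/4$ for Sperner's theorem, and noted that their method does not extend to the graph that arises here.

We first show that an intersecting subfamily of size at least $\Delta$ is close to a star, and then that small changes to a star cannot compete with the largest star. As in \cite{GHO}, we use the algorithm of Kleitman and Winston \cite{KW}. For $k\sim n/2$ we also use successive approximations and linked sets, ideas of Sapozhenko \cite{Sap} that were brought to this problem in \cite{HK2}. Our first approximation, however, comes from a spectral truncation. For $k=o(n)$ we count families by following a shrinking set of candidates, in the manner of Alon and R\"odl \cite{AR}. Removing heavy stars along the way gives the constant~$2$.

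Section~\ref{sec:main} states the technical results and deduces the theorems. Sections~\ref{sec:lemmas}--\ref{sec:local} prove these results.

\section{Proofs of Theorems \ref{thm:size}, \ref{thm:conj} and \ref{thm:threshold}}\label{sec:main}

By passing to subsequences, we may assume that $k/n\to\kappa\in[0,1/2]$, and that in each case distinction the same case holds for all $n$. Implicit constants may depend on $\kappa$ and on fixed parameters. Chernoff's bound is used without comment. For $S\subseteq V$ put $S_p=S\cap\cH$. Let $\Gamma(S)$ be the neighbourhood of $S$ in the Kneser graph, let $\Gamma_x(S)=\Gamma(S)\cap\cF_x$, and let $e(S)$ be the number of edges inside $S$. Thus $|\Gamma_x(u)|=d$ for $u\notin\cF_x$. Set
\begin{gather*}
\theta=\frac k{n-k}=\frac dD,\qquad q=\frac DN,\qquad L=\ln\frac nk,\qquad \ell=\ln(pD),\qquad \tau=\frac\ell q,\\
\lambda=pN\cdot\pr(\Bin(d,p)\le1),\qquad K=(pM)^{0.41}.
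\end{gather*}
We have $qM=(1-k/n)d$ and $k^2/n\le\ln(1/q)=O(k^2/n)$. If $\kappa<1/2$ then $d=N^{\Omega(1)}$, while if $\kappa=1/2$ then $D=e^{o(n)}$ and $N=2^{n-o(n)}$. Since $d\ge n/2-1$, we have $\lambda=e^{-\Omega(n)}$ when $p>0.9$. We often assume that
\begin{equation}\label{eq:R}
k\ge c\sqrt{n\ln n}\quad\text{and}\quad pd\ge1/10.
\end{equation}
In that case $\ln(N/d)=O(k^2/n)$ and $pM\ge e^{k^2/n}/20\ge n^{\Omega(1)}$, so a.a.s.\ $\Delta=(1+o(1))pM$.

We begin with two lemmas about the largest star.

\begin{lemma}\label{lem:deg}
Assume \eqref{eq:R} and $p\le0.9$. For each $x$, both the event $\deg(x)\ge\Delta-K$ and the event $\deg(x)>K+\max_{y\ne x}\deg(y)$ have probability $(1+o(1))/n$. Moreover, $\pr(t\le\Delta\le t+K)=o(1)$ for every $t=t(n)$.
\end{lemma}

\begin{lemma}\label{lem:HM}
Assume \eqref{eq:R} and $\lambda=\Omega(1)$. With probability at least $\lambda/(\lambda+2)-o(1)$, $\cH$ contains a Hilton-Milner family with at least $\Delta$ members, and hence is not EKR.
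\end{lemma}

Call a family \emph{$a$-close to a star} if, for some $x$, at most $a$ of its members avoid $x$. The next two propositions provide stability.

\begin{proposition}\label{prop:stab}\leavevmode
\begin{enumerate}
\item[(i)] Let $\kappa<1/2$. For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that $X\subseteq V$ and $|X|\le hM$, where $h\ge2$ and $pd\gg\ln^2h$. Then with probability $1-e^{-\Omega(pM)}$, every intersecting $I\subseteq X_p$ with $|I|\ge(1-\delta)pM$ is $\eps pM$-close to a star.
\item[(ii)] Let $\kappa=1/2$ and $pd\ge n/5$. There is a constant $\beta>0$ such that a.a.s.\ every intersecting $I\subseteq\cH$ with $|I|\ge\Delta$ is $e^{-\beta n}N$-close to a star.
\end{enumerate}
\end{proposition}

Suppose that $pD\to\infty$ and $q\to0$, and let $t_0$ be the least positive integer with $\Lambda(t_0)<1$. For $1\le t\le3\tau$, the number $\Lambda(t)^{1/t}$ is within a factor $e$ of $(pN/t)(1-q)^{(t-1)/2}$. As $pN=e^\ell/q$, this gives $t_0=(2+o(1))\tau$.

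\begin{proposition}\label{prop:generic}
Let $\sqrt{10n\ln\ln n}\le k=o(n)$, $pD\to\infty$ and $pd\le L^3$. Put $m=\max\{pM,2\tau\}$.
\begin{enumerate}
\item[(i)] A.a.s.\ $i(\cH)\ge(2-o(1))\tau$.
\item[(ii)] For every $\eps>0$ there is $\delta>0$ such that a.a.s.\ the following holds for every intersecting $I\subseteq\cH$ with $|I|\ge(1-\delta)m$. Either $I$ is $\eps m$-close to a star, or $|I|\le(2+\eps)\tau$ and no element lies in more than $\eps\tau$ members of $I$.
\item[(iii)] Assume also \eqref{eq:R}, $pM=(2+o(1))\tau$ and $\ln(1/q)\le(1+o(1))L$. Let $t=t_0+\lceil t_0^{0.4}\rceil$. Then a.a.s.\ every intersecting $I\subseteq\cH$ of size $t$ has more than $t/100$ members through some element.
\end{enumerate}
\end{proposition}

The last proposition deals with families close to a star. Given $a$, define
\[
\sigma_x=\max\big\{|A|-|\Gamma_x(A)_p|\colon A\subseteq\cH\setminus\cF_x,\ 1\le|A|\le a\big\}.
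\]

\begin{proposition}\label{prop:local}
Assume \eqref{eq:R} and $\lambda\to0$. If $\kappa<1/2$, let $a=\beta pM$ for a sufficiently small constant $\beta>0$. If $\kappa=1/2$, let $a=e^{-\beta n}N$ for any constant $\beta>0$. Then
\[
\pr(\sigma_x\ge0)\le O(\lambda)+e^{-\Omega(pd)}\qquad\text{and}\qquad\pr(\sigma_x\ge K)=o(1/n).
\]
\end{proposition}

Under these hypotheses $(1-p)^d\le1/(pN)$. Considering $p\le1/2$ and $p>1/2$ separately, we see that $pd\to\infty$, and that $pd\ge n/5$ if $\kappa=1/2$.

\begin{corollary}\label{cor:EKR}
Assume \eqref{eq:R} and $\lambda\to0$. If $\kappa=0$ and $pd\le L^3$, assume also that a.a.s.\ $\Delta\ge t_0$. Then $\cH$ is a.a.s.\ EKR.
\end{corollary}

\begin{proof}
We claim that, for some $a$ allowed in Proposition~\ref{prop:local}, a.a.s.\ every intersecting $I\subseteq\cH$ with $|I|\ge\Delta$ is $a$-close to a star. Unless $\kappa=0$ and $pd\le L^3$, this follows from Proposition~\ref{prop:stab}, with $X=V$ and $h=n/k$ in part (i).

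In the remaining case the assumption gives $pM\ge(2-o(1))\tau$. So it suffices to exclude the second alternative in Proposition~\ref{prop:generic}(ii), for small $\eps$. This is immediate if $pM/\tau$ stays bounded away from $2$. Suppose that $pM/\tau\to2$. Then $pd\sim2\ell$ and $\ell\sim L$. From $(1-p)^d\le1/(pN)=qe^{-\ell}$ we get $\ln(1/q)\le(1+o(1))L$. By Lemma~\ref{lem:deg}, a.a.s.\ $\Delta\ge t_0+\lceil t_0^{0.4}\rceil$. Proposition~\ref{prop:generic}(iii), applied to a subfamily of $I$, now proves the claim.

If $\cH$ is not EKR, some intersecting $I\subseteq\cH$ with $|I|\ge\Delta$ lies in no star. By the claim we may assume that $A=I\setminus\cF_x$ satisfies $1\le|A|\le a$ for some $x$. Since $I$ avoids $\Gamma_x(A)$, we have $\Delta\le|I|\le\deg(x)+\sigma_x$. Hence
\[
\pr(\cH\text{ is not EKR})\le o(1)+\sum_x\Big(\pr(\sigma_x\ge K)+\pr\big(\sigma_x\ge0,\ \deg(x)\ge\Delta-K\big)\Big).
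\]
If $p>0.9$, all terms are $o(1/n)$ by Proposition~\ref{prop:local}. Let $p\le0.9$. The event $\sigma_x\ge0$ is decreasing in $\cH\cap\cF_x$ and increasing in $\cH\setminus\cF_x$, and the reverse holds for $\deg(x)\ge\Delta-K$. By Harris's inequality \cite{Harris} the two events are negatively correlated. Lemma~\ref{lem:deg} and Proposition~\ref{prop:local} again make all terms $o(1/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
If $\kappa>0$ or $pd>L^3$, then $\tau=o(pM)$ and Proposition~\ref{prop:GHO}(1) applies. Otherwise use Proposition~\ref{prop:generic}. The lower bound is given by part (i) or by a star. As $m\gg\ln n$, a.a.s.\ $\Delta\le(1+o(1))m$, so the upper bound follows from part (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
By Proposition~\ref{prop:HK} we may assume that $k\ge\sqrt{(n\ln n)/5}$. Suppose first that $pd\ge1/10$. Then (HM) and Lemma~\ref{lem:HM} give $\lambda\to0$, and (G) gives $\Delta\ge t_0$ a.a.s. So Corollary~\ref{cor:EKR} applies.

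Now let $pd<1/10$. If $pN\le\ln^2n$, then a.a.s.\ $\cH$ itself is intersecting. Unless it lies in a star, a largest star together with one further edge is a Hilton-Milner family. So (HM) gives the conclusion. If $pN>\ln^2n$, then a.a.s.\ $\Delta\le1.1pM+O(\ln n)\le\min\{0.6pN,\,0.2/q\}$, which implies $\Lambda(\Delta)\ge1$. Thus (G) forces $\Delta\le2$ a.a.s. But a.a.s.\ $\cH$ has three pairwise intersecting edges, and these then contradict (HM).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
We have $pN(1-p)^d\le\lambda\le pN(1+pd)(1-p)^{d-1}$. If $n=2k+1$ then $d=k$ and $N=4^{k+o(k)}$. If $n\ge2k+2$ then $d=\Omega(n^2)$, so $p_0=o(1)$.

Let $p\ge(1+\eps)p_0$. The bounds above give $\lambda\to0$. If $\kappa=0$ and $pd\le L^3$, then $\ell\sim L$ and $pM\ge(2+\eps)\tau$, so a.a.s.\ $\Delta\ge t_0$. Corollary~\ref{cor:EKR} applies.

Let $D^{-1}\ll p\le(1-\eps)p_0$. If $n=2k+1$ or $1/10\le pd\le(1-\eps)\ln(N/d)$, then $\lambda\to\infty$ and Lemma~\ref{lem:HM} applies. Otherwise $pd\le\max\{1/10,(2-2\eps)L\}$. As $pD\to\infty$, this forces $\kappa=0$ and $pM\le(2-\eps)\tau$. By Theorem~\ref{thm:size}, a.a.s.\ $\Delta<i(\cH)$.
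\end{proof}

\section{Proofs of Lemmas \ref{lem:deg} and \ref{lem:HM}}\label{sec:lemmas}

Call $x$ the \emph{leader} if it is the only element of degree $\Delta$.

\begin{proof}[Proof of Lemma~\ref{lem:deg}]
Write $\varphi=pM$ and take an integer $h\in[6K,\varphi^{0.45}]$. Form $\cH'$ by adding to $\cH$ a uniformly random set of $h$ members of $\cF_x\setminus\cH$. With probability $1-n^{-\omega(1)}$ we have $|\deg(x)-\varphi|\le\varphi^{0.51}$, and every $y\ne x$ lies in at most a $0.6$ fraction of $\cF_x\setminus\cH$ and in at most $0.8h$ of the added sets. If in addition $\deg(x)\ge\Delta-K$, then $x$ is the leader of $\cH'$.

For a hypergraph $G$ in which $x$ has degree $j+h$, where $|j-\varphi|\le\varphi^{0.51}$,
\[
\frac{\pr(\cH'=G)}{\pr(\cH=G)}=\frac{\pr(\Bin(M,p)=j)}{\pr(\Bin(M,p)=j+h)}=\big(1+O(\varphi^{-0.49})\big)^h=1+o(1).
\]
By symmetry it follows that, for every $Z\subseteq\mathbb Z$,
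\[
\pr\big(\deg(x)\ge\Delta-K,\ \deg(x)\in Z\big)\le\frac{1+o(1)}n\,\pr(\Delta\in Z+h)+n^{-\omega(1)}.
\]
Taking $Z=\mathbb Z$, the expected number of $x$ with $\deg(x)\ge\Delta-K$ is at most $1+o(1)$. There is always one such $x$, so a.a.s.\ there is exactly one. This proves the first assertion. For the second, take $Z=[t,t+K]\cap\mathbb Z$, sum over $x$, and average over an unbounded number of values of $h$ for which the sets $Z+h$ are disjoint.
\end{proof}

For $u,u'\notin\cF_x$ put $w(u,u')=|\Gamma_x(u)\cap\Gamma_x(u')|/d$. If $|u'\setminus u|=j$, then
\[
w(u,u')=\frac1d\binom{n-k-1-j}{k-1}\le\Big(\frac{n-2k}{n-k-1}\Big)^j\le e^{-jk/(2n)}.
\]
In particular, if $\kappa=1/2$ then $w(u,u')=o(1)$ whenever $u\ne u'$. For any $\kappa$ and $0<\xi\le1/4$, at most $(en/(2\xi k))^{4\xi k}$ sets $u'$ have $j\le2\xi k$. Since $N\ge(n/k)^k$,
\begin{equation}\label{eq:overlap}
\big|\{u'\colon w(u,u')\ge e^{-\xi k^2/n}\}\big|\le N^{O(\xi\ln(1/\xi))}.
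\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:HM}]
Since $\lambda=\Omega(1)$, we have $p\le0.9$, and $Q=-d\ln(1-p)$ satisfies $e^Q=O(Q^2N/d)$. Hence $pd\le Q=O(k^2/n)=O(\ln K)$.

For $u\notin\cF_x$ let $E_{x,u}$ be the event that $u\in\cH$ and $|\Gamma_x(u)_p|\le1$. Let $Y$ count the pairs $(x,u)$ for which $E_{x,u}$ holds and $x$ is the leader. For such a pair, $u$ and the members of $\cH\cap\cF_x$ that meet it form a Hilton-Milner family of size at least $\Delta$.

Conditioning on $E_{x,u}$ or on $E_{x,u}\cap E_{x,u'}$ affects at most $2d+2$ sets, and leaves at most four of them in the hypergraph. In the natural coupling, with probability $1-n^{-\omega(1)}$ no degree changes by more than $K/2$. By Lemma~\ref{lem:deg}, the conditional probability that $x$ is the leader is therefore $(1+o(1))/n$. In particular $\ex Y=(1+o(1))(1-k/n)\lambda$.

Ignoring the common neighbours in the event $E_{x,u'}$ gives $\pr(E_{x,u}\cap E_{x,u'})\le\pr(E_{x,u})^2e^{Qw(u,u')}$ for $u\ne u'$. By \eqref{eq:overlap} with $\xi=\sqrt n/k$, the last factor is $1+o(1)$ for all but $N^{o(1)}$ sets $u'$. It is always at most $N^{1-\Omega(1)}$: for $\kappa<1/2$ because $e^Q=O(Q^2N/d)$, and for $\kappa=1/2$ because $w=o(1)$. Thus $\ex[Y(Y-1)]\le(1+o(1))(\ex Y)^2$, and the lemma follows from $\pr(Y>0)\ge(\ex Y)^2/\ex[Y^2]$.
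\end{proof}

\section{Proof of Proposition \ref{prop:stab}}\label{sec:stab}

Let $\mu$ be the uniform probability measure on $V$. Norms and inner products are taken with respect to $\mu$. Let $P$ be the adjacency matrix of the Kneser graph divided by $D$. By \cite{Lovasz}, its eigenvalues are $\theta_j=(-1)^j\prod_{i=0}^{j-1}\frac{k-i}{n-k-i}$ for $0\le j\le k$. The eigenspaces of $\theta_0,\dots,\theta_j$ span the polynomials of degree at most $j$ in the indicators $\one_{\cF_x}$, a space of dimension $\binom nj$. We write $f_j$ and $f_{\le j}$ for the corresponding projections of $f$. Note that $\theta_1=-\theta$ and
\begin{equation}\label{eq:eig}
|\theta_j|\le\min\Big\{\theta^j,\ \theta\,\frac{k-j+1}k\Big\}\qquad(j\ge1).
\end{equation}
For $f=\one_C$, expanding $\langle f,(P+\theta)f\rangle$ gives
\begin{equation}\label{eq:hoffman}
0\le N\sum_{j\ge1}(\theta_j+\theta)\|f_j\|^2=\frac{2e(C)}D+\theta\frac{|C|}M\big(M-|C|\big).
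\end{equation}

We use the following case of a removal lemma of Das and Tran.

\begin{proposition}[\cite{DT}]\label{prop:DT}
There is an absolute constant $C_*$ such that the following holds for $0\le\gamma\le(n-2k)/(C_*n)$. If $C\subseteq V$ satisfies $\big||C|-M\big|\le\gamma M$ and $e(C)\le\gamma Md$, then $C$ is $C_*\gamma\frac n{n-2k}M$-close to a star.
\end{proposition}

The \emph{Kleitman-Winston algorithm} takes an intersecting $I\subseteq X$ and starts with $C=X$ and $T=\emptyset$. It repeatedly removes from $C$ a vertex $v$ with the most neighbours in $C$, breaking ties by a fixed order. If $v\in I$, it adds $v$ to $T$ and also removes $\Gamma(v)$ from $C$. At all times $T\subseteq I\subseteq T\cup C$. If the stopping rule depends only on $C$, then the final $C$ is determined by $X$ and $T$, since the algorithm runs identically on $I$ and on $T$.

\begin{proof}[Proof of Proposition~\ref{prop:stab}(i)]
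This is the argument of \cite{GHO}, run inside $X$. Stop the algorithm when $|C|\le(1-3\delta)M$, or when no vertex of $C$ has more than $\delta q|C|$ neighbours in $C$. Each addition to $T$ shrinks $C$ by a factor $1-\delta q$, so $|T|\le s_0=1+\ln(2h)/(\delta q)$. The assumption $pd\gg\ln^2h$ gives $s_0\ln h=o(pM)$, and hence
\[
\sum_Tp^{|T|}\le(ehpM/s_0)^{s_0}=e^{o(pM)}.
\]
Fix $T$. If $|C|\le(1-3\delta)M$, then $|C_p|\le(1-2\delta)pM$ with probability $1-e^{-\Omega(pM)}$. Otherwise $2e(C)\le\delta q|C|^2$, so \eqref{eq:hoffman} gives $|C|\le M/(1-\delta)$, and then $e(C)\le\delta Md$. By Proposition~\ref{prop:DT}, $|C\setminus\cF_x|=O(\delta M)$ for some $x$. For small $\delta$ we get $|(C\setminus\cF_x)_p|\le\eps pM/2$ with probability $1-e^{-\Omega(pM)}$. These events are independent of the event $T\subseteq\cH$, and a union bound over $T$ finishes the proof.
\end{proof}

For the rest of this section $\kappa=1/2$, so $\theta\to1$. Define the \emph{defect} of $C\subseteq V$ by
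\[
\phi(C)=M-|C|+4e(C)/D.
\]
Let $j_0=\lceil k/2\rceil$, and let $\cS$ be the collection of sets $\{v\colon g(v)>1/2\}$, where $g$ has degree at most $j_0$. It contains all stars. Its VC-dimension is at most $\binom n{j_0}\le2^{0.82n}$, so the Sauer-Shelah lemma gives $\ln|\cS|\le2^{0.83n}$.

\begin{lemma}\label{lem:defect}
Let $C\subseteq V$ and $\phi=\phi(C)$. Then
\begin{enumerate}
\item[(a)] $e(C)\le D\phi$ and $\big||C|-M\big|\le3\phi$;
\item[(b)] $|C\triangle S|\le24\phi$ for some $S\in\cS$;
\item[(c)] only $O(\phi)$ vertices outside $C$ have at most $0.3D$ neighbours in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:hoffman}, $|C|-M\le3e(C)/D$, which gives (a). Consequently the right side of \eqref{eq:hoffman} is at most $2\phi$. Let $f=\one_C$. By \eqref{eq:eig}, $\theta_j+\theta\ge1/3$ for $j>j_0$, so $N\|f-f_{\le j_0}\|^2\le6\phi$. The set $S=\{f_{\le j_0}>1/2\}$ therefore satisfies (b). Finally, let $g=(P+\theta)f-\theta\one_V$. Its mean is $\theta(|C|-M)/M$, so
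\[
N\|g\|^2\le\frac N{M^2}(|C|-M)^2+2N\sum_{j\ge1}(\theta_j+\theta)\|f_j\|^2=O(\phi).
\]
Each vertex in (c) has $|g(v)|\ge\theta-0.3$.
\end{proof}

Call $C$ \emph{sparse} if each of its vertices has at most $D/100$ neighbours in $C$. The point of the next lemma is that the cost of describing a container is proportional to its own defect.

\begin{lemma}\label{lem:container}
Every intersecting family $I$ lies in a sparse set $C$ that is determined by a triple $(S,T_1,T_2)$, where $S\in\cS$, $T_1,T_2\subseteq V$ and $|T_1|+|T_2|=O(\phi(C)/D)$.
\end{lemma}

\begin{proof}
Among the sparse sets containing $I$, choose $C_0$ with the least defect $\phi_0$. Take $S\in\cS$ with $|S\triangle C_0|\le24\phi_0$. Start with $T_1=\emptyset$. While some $v\in C_0$ has at least $0.2D$ neighbours in $S'=S\setminus\Gamma(T_1)$, add $v$ to $T_1$. Each step removes from $S'$ at least $0.1D$ vertices of $S\setminus C_0$ and at most $D/100$ vertices of $C_0$. So at the end $|T_1|=O(\phi_0/D)$ and $|C_0\setminus S'|=O(\phi_0)$.

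Let $X$ be the set of vertices with fewer than $0.2D$ neighbours in $S'$. Then $C_0\subseteq X$. A vertex of $X\setminus C_0$ has either at least $0.1D$ neighbours in $C_0\setminus S'$, or at most $0.3D$ neighbours in $C_0$. Counting edges in the first case and using Lemma~\ref{lem:defect}(c) in the second, we get $|X|\le|C_0|+O(\phi_0)\le M+O(\phi_0)$.

Run the Kleitman-Winston algorithm from $X$ until the current set is sparse. Let $T_2$ be the set of selected vertices, and let $C$ be the union of $T_2$ and the final set. Then $C$ is sparse and contains $I$, so $\phi(C)\ge\phi_0$. Also
\[
\phi(C)\ge M-|C|\ge M-|X|+|T_2|D/100\ge|T_2|D/100-O(\phi_0).
\]
Thus both $|T_1|$ and $|T_2|$ are $O(\phi(C)/D)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}(ii)]
By Hoeffding's inequality and the bound on $|\cS|$, a.a.s.
\begin{equation}\label{eq:S}
\big||S_p|-p|S|\big|\le2^{0.92n}\qquad\text{for all }S\in\cS.
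\end{equation}
In particular $\Delta\ge pM-2^{0.92n}$. Let $0<\beta<10^{-3}$. No implicit constant below depends on $\beta$. Fix a sparse $C$ with $\phi=\phi(C)\ge e^{-2\beta n}N$. As $p=e^{-o(n)}$, we have $2^{0.92n}=o(p\phi)$. Take $S$ from Lemma~\ref{lem:defect}(b), and let $\nu$ be the size of a largest matching in the subgraph of the Kneser graph induced by $C_p$. We claim that with probability $1-e^{-\Omega(p\phi)}$,
\begin{equation}\label{eq:C}
|C_p|-|S_p|\le p(|C|-|S|)+p\phi/5\qquad\text{and}\qquad\nu\ge4pe(C)/D-p\phi/10.
\end{equation}

The first inequality involves only the at most $24\phi$ vertices of $C\triangle S$, so Chernoff's bound suffices. The second is trivial unless $e(C)/D\ge\phi/40$. Colour $C$ at random with $b=\lceil pD/25\rceil\le pD/20$ colours. Select each edge of $C_p$ that is a connected component of a colour class of $C_p$. The selected edges form a matching. As $C$ is sparse, each edge of $C$ is selected with probability at least $(p^2/b)(1-pD/(50b))\ge10p/D$. So $\ex\nu\ge10pe(C)/D$. Deleting a vertex lowers $\nu$ by at most one, and at most $2\nu$ vertices have this effect. For such a self-bounding function, McDiarmid and Reed \cite{MR} give $\pr(\nu\le\ex\nu-t)\le\exp\{-t^2/(4\ex\nu+2t/3)\}$. Taking $t=\ex\nu/2$ proves the claim.

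Under \eqref{eq:S} and \eqref{eq:C}, an intersecting subfamily of $C_p$ has size at most
\[
|C_p|-\nu\le pM-0.7p\phi+2^{0.92n}<\Delta.
\]
For $\psi\ge e^{-2\beta n}N$, the number of sets $C$ from Lemma~\ref{lem:container} with defect in $[\psi,2\psi]$ is at most
\[
|\cS|\exp\Big\{O\Big(\frac\psi D\ln\frac{ND}\psi\Big)\Big\}\le\exp\{O(\beta p\psi)\},
\]
since $\ln D=o(n)$ and $pD\ge n/5$. Choose $\beta$ small, and take a union bound over these sets and over the $O(n)$ dyadic values of $\psi$. It shows that a.a.s.\ every intersecting $I\subseteq\cH$ with $|I|\ge\Delta$ lies in a set $C$ with $\phi(C)<e^{-2\beta n}N$. By Lemma~\ref{lem:defect}(a) and Proposition~\ref{prop:DT}, such a set is $O(ne^{-2\beta n}N)$-close to a star.
\end{proof}

\section{Proof of Proposition \ref{prop:generic}}\label{sec:generic}

The hypotheses give $\ell\to\infty$, $\theta\le e^{-(1-o(1))\ell}$ and $1/q\ge\ln^{10}n$. Call $S\subseteq V$ \emph{flat} if $\mu(S)<e^{-5\ell}$ or if no element lies in more than $\ell^{-3}|S|$ members of $S$. Let
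\[
E(S)=\{v\in V\colon|\Gamma(v)\cap S|<(1-\ell^{-1/4})q|S|\}.
\]

\begin{lemma}\label{lem:mixing}
If $S$ is flat, then $\mu(S)\mu(E(S))\le e^{-(4-o(1))\ell}$.
\end{lemma}

\begin{proof}
We first prove a level-one inequality by an entropy argument, as is done for the cube in \cite{IMR}. Let $R\subseteq V$ be nonempty and $\pi=k/n$. Let $x_i$ be the proportion of members of $R$ containing $i$, and let $\xi=\max_ix_i\ge\pi$. By Maclaurin's inequality, $\prod_{i\in v}(x_i/\pi)$ has mean at most $1$ over $v\in V$. Restricting to $R$ and applying Jensen's inequality gives $\sum_ix_i\ln(x_i/\pi)\le\ln(1/\mu(R))$. Since $\sum_i(x_i-\pi)=0$, Taylor's theorem yields $\sum_i(x_i-\pi)^2\le2\xi\ln(1/\mu(R))$. Therefore
\[
\theta\|(\one_R)_1\|^2=\frac{n(n-1)}{(n-k)^2}\mu(R)^2\sum_i(x_i-\pi)^2\le8\xi\mu(R)^2\ln(1/\mu(R)).
\]
Write $E=E(S)$. We may assume that $\mu(S),\mu(E)\ge e^{-5\ell}$. Apply the inequality to $S$ with $\xi\le\ell^{-3}$ and to $E$ with $\xi\le1$. Together with \eqref{eq:eig}, this gives
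\[
(1-\ell^{-1/4})\mu(S)\mu(E)\ge\langle\one_E,P\one_S\rangle\ge(1-40\ell^{-1/2})\mu(S)\mu(E)-\theta^2\sqrt{\mu(S)\mu(E)}.
\]
Hence $\mu(S)\mu(E)\le4\ell^{1/2}\theta^4$.
\end{proof}

Call a family or sequence of $k$-sets \emph{light} if no element lies in more than $\ell^{-4}/q$ of its members.

\begin{lemma}\label{lem:count}
In the following, all $k$-sets are uniform and independent, and the error terms are uniform in the parameters.
\begin{enumerate}
\item[(a)] Let $y,z\ge0$ with $y+z\le3$, and let $J\subseteq[n]$ with $|J|\le\ell^8$. The probability that $(z+y)\tau$ sets are pairwise intersecting, that the first $z\tau$ meet $J$, and that the others form a light sequence is at most
\[
\exp\big\{-\ell\tau\big(z+yz+y^2/2-2\max\{y+z-2,0\}^2-o(1)\big)\big\}.
\]
\item[(b)] Let $0\le s\le y\le2$, and let $X,Y,Y'$ be sequences of lengths $s\tau$, $(y-s)\tau$ and $(y-s)\tau$. The probability that both concatenations $XY$ and $XY'$ are intersecting and light is at most $\exp\{-\ell\tau(y^2-s^2/2-o(1))\}$.
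\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{flatten} a set $S$, repeat the following until $S$ is flat: take the least $x$ lying in more than $\ell^{-3}|S|$ members of $S$, and delete $\cF_x$ from $S$. Given $v_1,v_2,\dots$, obtain $S_0$ by flattening $V$, and $S_i$ by flattening $S_{i-1}\setminus\Gamma(v_i)$. Each deletion multiplies the measure by at most $1-\ell^{-3}$. So at most $5\ell^4+1$ stars are deleted in the whole process.

Let $a_0=0$. Call step $i$ \emph{ordinary} if $\mu(S_i)\le\exp\{-(1-\ell^{-1/4})q(a_{i-1}+1)\}$, and then put $a_i=a_{i-1}+1$. Otherwise call it \emph{exceptional} and put $a_i=a_{i-1}$. Thus $\mu(S_i)\le\exp\{-(1-\ell^{-1/4})qa_i\}$ for all $i$. At an exceptional step we must have $v_i\in E(S_{i-1})$ and $\mu(S_{i-1})\ge e^{-qi}$.

(a) Call the steps $i>z\tau$ \emph{late}. Call an ordinary late step \emph{lost} if $v_i\notin S_{i-1}$. On the event in question, such a $v_i$ lies in a deleted star, so by lightness only $O(1/q)=o(\tau)$ steps are lost. Prescribe which steps are exceptional and which are lost. There are $e^{O(\tau)}$ choices, and each determines all the $a_i$. Put $u_i=i/\tau$. Given the past, step $i$ behaves as prescribed with probability at most $e^{-\ell(c_i-o(1))}$, where
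\[
c_i=\begin{cases}
4-u_i&\text{if it is exceptional (by Lemma~\ref{lem:mixing}),}\\
1&\text{if it is ordinary and not late (as $v_i$ must meet $J$),}\\
a_{i-1}/\tau&\text{if it is ordinary, late and not lost (as $v_i\in S_{i-1}$),}\\
0&\text{if it is lost.}
\end{cases}
\]
Compare $c_i$ with the baseline that equals $u_i$ on late steps and $1$ on the others. The baseline sums to $\tau(z+yz+y^2/2+o(1))$. Lost steps reduce the sum by $o(\tau)$. An exceptional step has its own term replaced by $4-u_i$, and lowers each subsequent late term by at most $1/\tau$. If it is not late, its net contribution is at least $3-u_i-y\ge0$. If it is late, its net contribution is at least $4-2u_i-(y+z-u_i)=4-y-z-u_i$. The negative contributions therefore total at most $\tau(2\max\{y+z-2,0\}^2+o(1))$ in absolute value.

(b) Run the process on $X$, and continue it separately on $Y$ and on $Y'$. All steps are now late, and the baseline sums to $\tau(y^2-s^2/2+o(1))$. An exceptional step at time $u_i$ affects at most $2(y-u_i)\tau$ subsequent steps. Its net contribution is at least $4-2u_i-2(y-u_i)\ge0$.
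\end{proof}

Every family $I$ with $|I|\le\ell^4/q$ can be \emph{split} into a light part $I_0$ and a part $I_1$ whose members all meet a set $J$ with $|J|\le\ell^8$. Indeed, while some $x$ lies in more than $\ell^{-4}/q$ of the remaining members, add $x$ to $J$ and move those members to $I_1$. There are $e^{O(\ell^8\ln n)}=e^{o(\tau)}$ possible sets $J$.

\begin{proof}[Proof of Proposition~\ref{prop:generic}(i)]
Fix a small $\eps>0$ and let $y=2-\eps$. We build an intersecting sequence of $y\tau$ distinct sets one at a time. Let $R$ be the set of available choices. All nontrivial eigenvalues of $P$ are at most $\theta^2$. So while $\mu(R)\ge e^{-(2-\eps/2)\ell}$, the average degree inside $R$ is at most $D(\mu(R)+\theta^2)=(1+o(1))q|R|$, and $q|R|\to\infty$. By Markov's inequality, at least $|R|/\ell$ choices remove at most $(1+o(1))q|R|$ sets from $R$. Making only such choices keeps $\mu(R)\ge e^{-(1+o(1))qi}$ after $i$ steps. Hence $y\tau$ random sets are distinct and pairwise intersecting with probability at least
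\begin{equation}\label{eq:lower}
\exp\{-\ell\tau(y^2/2+o(1))\}.
\end{equation}
By Lemma~\ref{lem:count}(a), summed over $J$ and the positions of $I_1$, the sequences whose split has $|I_1|=z\tau$ contribute at most $\exp\{-\ell\tau(y^2/2+z-z^2/2-o(1))\}$. As $z-z^2/2\ge\eps z/2$, almost all the sequences have $z=o(1)$. Discard their parts $I_1$. We obtain, for some $t=(y-o(1))\tau$, a collection $\mathcal I$ of light intersecting families of size $t$, such that $|\mathcal I|\,t!/N^t$ is still bounded below as in \eqref{eq:lower}.

Let $I,I'\in\mathcal I$ be uniform and independent, also of $\cH$. For $j=s\tau$, Lemma~\ref{lem:count}(b) gives
\[
p^{-j}\pr(|I\cap I'|=j)\le\frac{t!^2}{j!\,(t-j)!^2}(pN)^{-j}e^{\ell\tau(s^2/2+o(1))}\le e^{-\ell\tau(s-s^2/2-o(1))},
\]
because the ratio of factorials is at most $2^tt^j$ and $t/(pN)\le2\ell e^{-\ell}$. So the sum of the left side over $j\ge\eps\tau$ is at most $\zeta^2$, for some positive $\zeta\to0$.

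We finish with the planting argument of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Let $Z(G)=p^{-t}|\{I'\in\mathcal I\colon I'\subseteq G\}|/|\mathcal I|$. The law of $\cH\cup I$ has density $Z$ with respect to the law of $\cH$, so $\pr(Z(\cH\cup I)\le\zeta)\le\zeta$. The families $I'$ with $|I\cap I'|\ge\eps\tau$ contribute at most $\zeta^2$ to $\ex Z(\cH\cup I)$. Hence with probability at least $1-2\zeta$, some $I'\subseteq\cH\cup I$ has $|I\cap I'|<\eps\tau$. Then $I'\setminus I$ is an intersecting subfamily of $\cH$ of size at least $(2-2\eps-o(1))\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}(ii)]
Let $\eps$ be small. A.a.s.\ $\Delta\le(1+o(1))m$, and then either alternative implies $|I|\le2m$. So it suffices to treat families with $|I|\le3m$. These can be split, since $m=O(\ell^3/q)$.

For $t=(y+z)\tau\in[\tau,3\tau]$ we have $2^t(pN)^t/t!\le e^{\ell t}$. By Lemma~\ref{lem:count}(a), the expected number of intersecting subfamilies of $\cH$ that have a split with $|I_0|=y\tau$ and $|I_1|=z\tau$ is at most
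\[
\exp\big\{\ell\tau\big(y(1-z-y/2)+2\max\{y+z-2,0\}^2+o(1)\big)\big\}.
\]
Let $\delta_1$ be given by Proposition~\ref{prop:stab}(i) for $\eps/2$. Put $\zeta=\min\{\eps,\delta_1\}/4$ and $\delta=\zeta/8$. The expectation is $e^{-\Omega(\ell\tau)}$ when $(y,z)=(2+\zeta,0)$, and also when $y,z\ge\zeta$ and $y+z=2-\zeta/4$. So a.a.s.\ none of these $O(\tau)$ pairs occurs. Passing to subfamilies, we see that each $I$ under consideration satisfies either $|I_0|<\zeta\tau$, or both $|I_1|<\zeta\tau$ and $|I_0|<(2+\zeta)\tau$. The latter gives the second alternative.

In the former case $|I_1|\ge(1-\delta_1)m$. Couple $\cH$ inside $\cH^k(n,m/M)$, and apply Proposition~\ref{prop:stab}(i) to the larger hypergraph with $X=\bigcup_{x\in J}\cF_x$ and $h=\ell^8$. This is allowed since $md/M\ge2\ell$. The failure probability $e^{-\Omega(m)}$ permits a union bound over $J$. So $I_1$ is $\eps m/2$-close to a star, and $I$ is $\eps m$-close to it.
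\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}(iii)]
Here $k^2/n=\Theta(\ln n)$, $\theta=n^{-1/2+o(1)}$ and $t\sim pM\sim2L/q\le\theta^{-1-o(1)}$. Let $h=\lceil\ln^2n\rceil$ and $g=\lceil t/100\rceil$. Call a family of at most $t$ sets in $V$ \emph{admissible} if any two members share at most $h$ elements and no element lies in more than $g$ members. Since $pN=n^{O(1)}$, a.a.s.\ no two members of $\cH$ share more than $h$ elements. So it suffices to exclude admissible intersecting families of size $t$.

Let $\pi_j(r)$ be the maximum, over admissible families of size $j$, of the probability that a uniform $r$-set meets all members. Put $\pi_j(r)=1$ for $j\le0$. We claim that for $0\le j<t$ and $k\le r\le k+100h$,
\begin{equation}\label{eq:rec}
\pi_{j+1}(r)\le\big(1-q+O(h\theta q)\big)\pi_j(r)+O(Lh\theta q)\,\pi_{j-g}(r+h).
\end{equation}
Let $A_1,\dots,A_j,B$ be admissible, and let $U$ be the family of $r$-sets meeting every $A_l$. A uniform $r$-set $v$ avoids $B$ with probability $q_r=(1-O(h\theta))q$. Form $v'$ by replacing the elements of $v\cap B$ with distinct random elements outside $v\cup B$. Then $v'$ is uniform among the $r$-sets avoiding $B$, so
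\[
\pr(v\in U,\ v\cap B\ne\emptyset)=\pr(v\in U)-q_r\pr(v'\in U)\le(1-q_r)\pr(v\in U)+q\,\pr(v\in U,\ v'\notin U).
\]
In the last event there are $l$ and $x\in A_l\cap B$ such that $v$ contains $x$, avoids $A_l\setminus B$, and meets the at least $j-g$ sets $A_{l'}$ that avoid $x$. There are at most $th$ pairs $(l,x)$. The first two conditions have probability $O(\theta q)$. Given them, $v\setminus\{x\}$ is a uniform $(r-1)$-subset of $Y=[n]\setminus((A_l\setminus B)\cup\{x\})$. By Markov's inequality, a uniform $(r+h)$-set has at least $r$ elements in $Y$ with probability at least $1/2$. In that case it contains a uniform $(r-1)$-subset of $Y$. So the third condition has conditional probability at most $2\pi_{j-g}(r+h)$. As $tq=O(L)$, this proves \eqref{eq:rec}.

We show by induction on $b=0,\dots,100$ that $\pi_j(r)\le(1+\theta^{0.9})(1-q)^j$ whenever $j\le\min\{bg,t\}$ and $k\le r\le k+(100-b)h$. This is trivial for $b=0$. Since $(1-q)^{-g}\le\theta^{-0.03}$, the induction hypothesis bounds the last term of \eqref{eq:rec} by $O(Lh\theta^{0.97}q)(1-q)^j$. Iterating \eqref{eq:rec} at most $t$ times gives $\pi_j(r)\le(1+O(L^2h\theta^{0.97}))(1-q)^j$, as required.

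As $t/(pN)=O(\theta)$, the expected number of admissible intersecting subfamilies of size $t$ is at most
\[
\frac{(pN)^t}{t!}\prod_{j=0}^{t-1}\pi_j(k)\le\Lambda(t)e^{2t\theta^{0.9}}.
\]
For $t_0\le s<t$ we have $\Lambda(s+1)/\Lambda(s)\le(pN/s)(1-q)^s=\theta^{1-o(1)}$, so $\Lambda(t)\le\exp\{-t_0^{0.4}\}$. Since $t\theta^{0.9}\le t^{0.1+o(1)}$, the expectation tends to zero.
\end{proof}

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

Fix $x$. For $B\subseteq\cF_x$ and $\alpha>0$, let $C_\alpha(B)$ be the set of vertices with at least $\alpha d$ neighbours in $B$. It is disjoint from $\cF_x$.

\begin{lemma}\label{lem:expand}\leavevmode
\begin{enumerate}
\item[(a)] If $\kappa<1/2$, then for every $\eta>0$ there is $\beta>0$ such that $|B|\le\beta M$ implies $|C_\eta(B)|\le\eta|B|$.
\item[(b)] If $\kappa=1/2$, then for every $\beta>0$ there is $\eta>0$ such that $|B|\le e^{-\beta n}N$ implies $|C_{1-\eta}(B)|\le(1-\eta)|B|$.
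\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=\one_B$, so that $Pf\ge\alpha\theta$ on $C_\alpha(B)$.

Suppose that $\kappa=0$. Take $\beta=\eta/2$ and $g=f-(|B|/M)\one_{\cF_x}$. Then $Pg\ge\eta\theta/2$ on $C_\eta(B)$. The variance of a linear function on $\cF_x$ is at most its variance on $V$, because $\frac{(k-1)(n-k)}{(n-1)(n-2)}\le\frac{k(n-k)}{n(n-1)}$. Since $g$ is supported on $\cF_x$ and has mean zero, $\|g_1\|^2=\langle g,g_1\rangle\le\sqrt{k/n}\,\|g\|\|g_1\|$. So $\|Pg\|^2\le(\theta^3+\theta^4)\mu(B)$, and $|C_\eta(B)|\le8\theta|B|/\eta^2$.

Suppose that $0<\kappa<1/2$. By hypercontractivity on the slice \cite{LY} (see also \cite{FOW}), for each $j$ there is $c_j=c_j(\kappa)$ such that $\|g\|_4\le c_j\|g\|_2$ for all $g$ of degree at most $j$. H\"older's inequality then gives $\|f_{\le j}\|^2\le c_j^2\mu(B)^{3/2}$. Hence $\|Pf\|^2\le(c_j^2\sqrt\beta+\theta^{2j})\mu(B)$. Choose $j$ large and then $\beta$ small.

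Suppose that $\kappa=1/2$. Choose a constant $\gamma\in(0,1/2)$ such that $j=\lceil\gamma k\rceil$ satisfies $\binom nj\le e^{\beta n/2}$. By symmetry, the matrix of the projection $f\mapsto f_{\le j}$ has all diagonal entries equal to $\binom nj/N$, and hence no larger entry. So $\|f_{\le j}\|^2\le\binom nj\mu(B)^2=o(\mu(B))$. By \eqref{eq:eig}, $\|Pf\|^2\le((1-\gamma)^2\theta^2+o(1))\mu(B)$, and $\eta=\gamma/4$ works.
\end{proof}

Write $Q=pd$, and recall that $Q\to\infty$. Given a nonempty $A\subseteq\cH\setminus\cF_x$, we build a set $T\subseteq A$, starting from $T=\emptyset$. Throughout, $B=\Gamma_x(T)$ and $s=|T|$. An \emph{$\alpha$-step} adds to $T$ a member of $A\setminus C_\alpha(B)$. It increases $|B|$ by more than $(1-\alpha)d$.

\begin{proof}[Proof of Proposition~\ref{prop:local} for $\kappa<1/2$]
We show that $\pr(\sigma_x\ge j)\le2^{-j}(O(\lambda)+e^{-\Omega(Q)})$ for all $j\ge0$, which gives both assertions. For fixed $T,C\subseteq V\setminus\cF_x$, $b\ge0$ and $z\ge2$, Markov's inequality gives
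\begin{equation}\label{eq:tail}
\pr\big(T\subseteq\cH,\ |B_p|+j\le b+|(C\setminus T)_p|\big)\le p^s2^{-j}z^b\exp\big\{-(1-1/z)p|B|+zp|C|\big\}.
\end{equation}
Choose a small constant $\eps$, then a much smaller $\eta$, and let $\beta_0$ be given by Lemma~\ref{lem:expand}(a). Put $s^*=\lfloor\beta_0M/d\rfloor$. If $\beta\le\eta\beta_0/2$, then $a\le\eta Qs^*$.

Let $A$ witness $\sigma_x\ge j$. Make $\eta$-steps until none is possible or $s=s^*$, and let $C=C_\eta(B)$. In either case
\[
|B_p|+j\le|A|\le s+\eta Qs+|(C\setminus T)_p|,\qquad|B|\ge(1-\eta)ds,\qquad|C|\le\eta ds.
\]
Apply \eqref{eq:tail} with $z=\eta^{-1/2}$ and sum over $T$. The probability that this happens for a given $s\ge1$ is at most
\begin{equation}\label{eq:coarse}
2^{-j}\big(pNe^{-(1-\eps)Q}\big)^s/s!.
\end{equation}
If $Q\ge2\ln(pN)$, these bounds sum to $2^{-j}e^{-\Omega(Q)}$ and we are done.

Otherwise $Q=O(k^2/n)$ and $p=N^{-\Omega(1)}$. Hence $\lambda\sim pNQe^{-Q}$, and in particular $pN\le e^Q$. Put $s_1=\lceil e^{2\eps Q}\rceil$. For small $\eps$ we have $s_1\le s^*$, since $M/d\ge e^{k^2/n}/2$. We now begin the construction with $(1/Q)$-steps, which are also $\eta$-steps. If $s_1$ of them can be made, we continue as before. The bounds \eqref{eq:coarse} for $s\ge s_1$ sum to $2^{-j}e^{-\Omega(Q)}$.

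If not, we stop with $s<s_1$, $|B|\ge(1-1/Q)ds$ and $A\subseteq C=C_{1/Q}(B)$. Every $u'\in C$ has $w(u,u')\ge1/(Qs)\ge e^{-3\eps Q}$ for some $u\in T$. By \eqref{eq:overlap}, $|C|\le sN^{O(\eps\ln(1/\eps))}$, so $Qp|C|\le s$ for small $\eps$. Apply \eqref{eq:tail} with $b=s$ and $z=Q$. The total probability in this case is at most
\[
2^{-j}\sum_{s\ge1}\frac{(e^3pNQe^{-Q})^s}{s!}=2^{-j}O(\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local} for $\kappa=1/2$]
Recall that $Q\ge n/5$ and $(1-p)^d\le1/(pN)=N^{-1+o(1)}$. Call two sets outside $\cF_x$ \emph{linked} if they have a common neighbour in $\cF_x$. The resulting graph $G$ has degree at most $D^2=e^{o(n)}$. Call $A\subseteq\cH\setminus\cF_x$ \emph{bad} if it is connected in $G$, $1\le|A|\le a$ and $|\Gamma_x(A)_p|\le|A|$. We claim that with probability $1-e^{-\Omega(Q)}$, every bad set is a singleton.

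Take $\eta$ from Lemma~\ref{lem:expand}(b) for $\beta/2$. The lemma applies, since $|B|\le da\le e^{-\beta n/2}N$. Given a bad $A$, make $(1-\eta)$-steps for as long as possible. Then $A\subseteq C=C_{1-\eta}(B)$ and $|B|\ge\eta ds$. Every member of $A$ is within distance one of $T$ in $G$, so $T$ is connected in the cube of $G$. In a graph of maximum degree $b$, each vertex lies in at most $(eb)^{s-1}$ connected sets of size $s$. So there are at most $Ne^{o(ns)}$ choices for $T$.

We have $|B_p|\le|A|\le|C_p|$, although $|C|\le(1-\eta)|B|$. For a fixed $T$ this has probability $e^{-\Omega(Qs)}$. Hence, for a large constant $s_0$, the values $s>s_0$ contribute $e^{-\Omega(Q)}$ in total. If $s\le s_0$, then $C=T$, because $w(u,u')=o(1)$ for $u\ne u'$. So $A=T$. If also $s\ge2$, then $|B|\ge1.9d$ and $|B_p|\le s_0$. The probability that such a $T$ exists is at most $Ne^{o(n)}(1-p)^{1.8d}\le e^{-Q/2}$. This proves the claim.

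The quantity $|A|-|\Gamma_x(A)_p|$ is additive over the components of $G[A]$. So when the claim holds, $\sigma_x\ge0$ requires a bad singleton, and $\sigma_x$ is at most the number of bad singletons. The expected number of these is at most $\lambda$. Since $K\ge n^2$, both assertions follow from Markov's inequality.
\end{proof}

\section{Concluding remarks}

For $k\ge\sqrt{(1/2+\eps)n\ln n}$, the extra assumption in Corollary~\ref{cor:EKR} follows from $\lambda\to0$. Together with Lemma~\ref{lem:HM}, this shows that for such $k$ and $pd\ge1/10$, the hypergraph $\cH$ is a.a.s.\ EKR if and only if $\lambda\to0$. For example, when $n=2k+1$ the transition takes place at $p=\frac34+\frac{\ln k}{8k}+O(\frac1k)$.

We have not determined $i(\cH)$ asymptotically when $pD$ tends to a positive constant. For $k$ between $\frac12\sqrt{n\ln n}$ and $\sqrt{\frac12n\ln n}$, we have shown that (G) is necessary only up to a factor $1+o(1)$ in $p$. It would be interesting to know whether it is exactly necessary there, as it is in Proposition~\ref{prop:HK}.

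\end{document}
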